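\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Env}{\mathcal{U}}
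\newcommand{\Disp}{\mathcal{H}}
\newcommand{\Test}{\mathrm{C}^\infty_c}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\dd}{\mathrm{d}}

\title{Quasi-isometries of rigid Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all quasi-isometries of the quaternionic Heisenberg group up to bounded distance. They are parametrized by a graded automorphism and a solution of a linear inequality. The same description holds for every rigid Carnot group of step two. For rigid groups of any step, the horizontal part of a quasi-isometry is linear up to a logarithmic error. We also answer three questions of Xie in the negative. In particular, every non-Abelian simply connected nilpotent Lie group has a quasi-isometry that does not coarsely preserve the cosets of its lower central series.
\end{abstract}

\maketitle

\section{Introduction}
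A Carnot group of step \(s\) is a simply connected Lie group \(G\) whose Lie algebra is graded as
\[\lie{g}=V_1\oplus V_2\oplus\ldots\oplus V_s,\qquad V_s\neq 0,\]
and generated by \(V_1\). Examples are the Heisenberg groups and their quaternionic analogues, for which \(V_1=\mathbb{H}^n\) and \(V_2=\operatorname{Im}\mathbb{H}\). Measuring the length \(\ell(c)\) of horizontal curves \(c\), which are those tangent to the left translates of \(V_1\), gives a left-invariant distance \(d\). A map \(f\colon G\to G\) is a quasi-isometry if its image is coarsely dense and there are \(\Lambda\geq1\) and \(C\geq 0\) with
\[\Lambda^{-1}d(g,h)-C\leq d(f(g),f(h))\leq\Lambda d(g,h)+C\quad\text{for all }g,h\in G.\]
One obtains the same maps when \(d\) is replaced by a left-invariant Riemannian distance.

Pansu \cite{pansu} showed that every bi-Lipschitz homeomorphism of the quaternionic Heisenberg group is affine. Kleiner asked whether its quasi-isometries are at bounded distance from affine maps, and Cornulier asked whether any simply connected nilpotent Lie group has this property. Both questions are recorded and answered in \cite{xie}. There, Xie observed that the shear \(g\mapsto g\cdot\varphi(\pi(g))\) is a quasi-isometry for each Lipschitz map \(\varphi\colon V_1\to V_s\), where \(\pi\colon G\to V_1\) is the projection. He called the compositions of left translations, automorphisms and shears \emph{generalized affine} and posed the following problems in \cite[Section~4]{xie}.
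\begin{enumerate}[(Q1)]
\item Is each quasi-isometry of the quaternionic Heisenberg group at bounded distance from a generalized affine map?
\item Let \(N\) be a simply connected nilpotent Lie group whose asymptotic cone has no Heisenberg factor. Do its quasi-isometries coarsely permute the cosets of each term of the lower central series?
\item Let \(N\) be a Carnot group without a Heisenberg direct factor. Do its bi-Lipschitz homeomorphisms permute these cosets?
\end{enumerate}

Most of what is known about quasi-isometries of nilpotent groups comes from rescaling or from averaging. The first method leads to bi-Lipschitz maps of Carnot groups, for which there are strong rigidity theorems, see \cite{pansu,capognacowling,cowlingottazzi,kmx}. The second was used by Shalom \cite{shalom} and Sauer \cite{sauer} to show that the real cohomology is a quasi-isometry invariant. Recently, Mukherjee, Samanta and Thandar \cite{mst} related the two methods through a convex set of linearizations attached to a quasi-isometry. Both procedures lose sublinear errors, so that they do not describe a map up to bounded distance.

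In this article, we keep track of these errors. We call a Carnot group \emph{rigid} if its contact vector fields form a finite-dimensional space and its bi-Lipschitz homeomorphisms are affine. This holds whenever all graded automorphisms act on \(V_1\) by similarities, in particular for the quaternionic and octonionic Heisenberg groups. For every quasi-isometry \(f\) of a rigid Carnot group we find a unique graded automorphism \(A\) such that
\begin{equation}\label{eq:log}
\abs*{\pi(f(g))-\pi(f(h))-A(\pi(g)-\pi(h))}\leq C\log(2+d(g,h))\quad\text{for all }g,h\in G.
\end{equation}
This is Theorem~\ref{res:log}. To prove it, we decompose \(\pi\circ f\) into pieces that live on dyadic scales. On each scale, \(f\) solves the linear equation for contact vector fields up to a quadratic term. As this equation is of finite type, the size of a piece is bounded by a quadratic expression in the sizes of all pieces. The resulting recursion forces the pieces to be uniformly bounded.

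In step two, this leads to a complete description, see Theorem~\ref{res:classification}. Let \(\Disp\) be the vector space of Lipschitz maps \(u\colon G\to V_1\) of sublinear growth for which there is \(C\geq0\) with
\[\abs*{\oint_c[u,\dd\pi]}\leq C\ell(c)\quad\text{for all closed horizontal curves }c.\]
Up to bounded distance, the quasi-isometries of a rigid Carnot group of step two are exactly the maps \(A\circ(\pi+u,\zeta)\). Here, \(A\) is a graded automorphism, \(u\in\Disp\) is arbitrary, and \(u\) determines \(\zeta\) up to adding an arbitrary Lipschitz map \(G\to V_2\). Moreover, the elements of \(\Disp\) have bounded mean oscillation. The situation resembles John's theorem \cite{john} on Euclidean maps of small strain, whose local rotation has bounded mean oscillation but can be unbounded.

The analogue of the logarithmic spiral shows that \eqref{eq:log} cannot be improved in step two. Therefore, the answer to (Q1) is no, even if one allows shears that depend on all coordinates. The same construction shows that the conclusion of (Q2) fails for every non-Abelian \(N\). Lastly, we answer (Q3) in the negative with a group of dimension \(10\). In step three or more we obtain the estimate \eqref{eq:log}, but no description of all quasi-isometries.

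Section~\ref{sec:carnot} contains the notation and some facts on rigid Carnot groups. The linear estimate and the dyadic decomposition are the subject of Section~\ref{sec:contact}. They are combined in Section~\ref{sec:log} to prove \eqref{eq:log}. Groups of step two are treated in Section~\ref{sec:step_two}, and the three questions in Section~\ref{sec:questions}.

\section{Carnot groups and their quasi-isometries}\label{sec:carnot}
Let \(G\) be a Carnot group of step \(s\geq 2\). We identify it with \(\lie{g}\) through the exponential map, so that the unit is \(0\) and the Lebesgue measure is a Haar measure. Fix an inner product on \(\lie{g}\) for which the layers are orthogonal, and an orthonormal basis \(X_1,\ldots,X_m\) of \(V_1\). An element \(X\in\lie{g}\) also denotes the corresponding left-invariant vector field, whereas \(X^R\) is the right-invariant one. We write \(\nabla=(X_1,\ldots,X_m)\) and \(v=(v_1,\ldots,v_s)\) for the components of \(v\in\lie{g}\). Horizontal curves are always assumed to be Lipschitz.

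The dilations are given by \(\delta_r(v)=(rv_1,\ldots,r^sv_s)\). Unless stated otherwise, the degree of a polynomial or of a differential operator refers to them. The automorphisms commuting with the dilations are called \emph{graded}. They form a group \(\Aut_\delta(G)\), which we regard as a closed subgroup of \(\GL(V_1)\).

\subsection{Rigid Carnot groups}
A map \(v\colon G\to\lie{g}\) defines a vector field by left translation. Its local flow preserves the horizontal distribution if and only if \(Xv+[X,v]\) takes values in \(V_1\) for all \(X\in V_1\).

\begin{definition}
The \emph{contact operator} \(L\) is defined on \(\lie{g}\)-valued distributions \(v\) by
\[(Lv)_{k,l}=X_lv_k+[X_l,v_{k-1}]\quad\text{for }2\leq k\leq s,\ 1\leq l\leq m.\]
\end{definition}

\begin{definition}\label{def:rigid}
The Carnot group \(G\) is \emph{rigid} if
\begin{enumerate}
\item\label{item:finite} the smooth solutions of \(Lv=0\) on \(G\) form a finite-dimensional space,
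\item\label{item:affine} every bi-Lipschitz homeomorphism of \((G,d)\) that fixes \(0\) belongs to \(\Aut_\delta(G)\).
\end{enumerate}
\end{definition}

In \cite{ottazziwarhurst,kmx} the word is used for a finiteness condition like \ref{item:finite} alone. We will need both properties.

\begin{example}\label{ex:conformal}
Suppose that \(\Aut_\delta(G)\) acts on \(V_1\) by similarities. Then every contact vector field is conformal. By Pansu's differentiation theorem \cite{pansu}, every bi-Lipschitz homeomorphism is \(1\)-quasiconformal, and thus smooth and conformal by \cite{capognacowling}. Cowling and Ottazzi \cite{cowlingottazzi} show that the conformal vector fields form a finite-dimensional space. They also show that conformal maps are affine, except on the nilpotent Iwasawa factors of simple Lie groups of real rank one, where they are M\"obius transformations. A M\"obius transformation that is defined on all of \(G\) is affine. Hence \(G\) is rigid.

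The hypothesis holds for the quaternionic and octonionic Heisenberg groups by \cite{pansu}. It also holds for all groups whose graded automorphisms are scalar on \(V_1\).
\end{example}

\subsection{Regular quasi-isometries}
For a smooth map \(f\colon G\to G\) we denote by \(f^{-1}Xf\colon G\to\lie{g}\) its left logarithmic derivative along \(X\). Call a quasi-isometry \(f\) \emph{regular} if it is smooth and all \(f^{-1}X_lf\) are bounded. In this case, \(\pi\circ f\) is Lipschitz for \(d\).

\begin{lemma}\label{res:regular}
Every quasi-isometry \(f\) of \(G\) is at bounded distance from a regular one.
\end{lemma}
\begin{proof}
In this proof, distances are taken in the left-invariant Riemannian metric. Choose a maximal \(1\)-separated subset of \(G\), and split it into finitely many \(5\)-separated subsets \(\Gamma_1,\ldots,\Gamma_n\). Let \(\chi\colon G\to[0,1]\) be smooth, equal to \(1\) on the unit ball and supported in the open ball of radius \(2\). Put \(f_0=f\). If \(g\) has distance less than \(2\) from \(p\in\Gamma_i\), let
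\[f_i(g)=f(p)\exp\Bigl(\bigl(1-\chi(p^{-1}g)\bigr)\log\bigl(f(p)^{-1}f_{i-1}(g)\bigr)\Bigr),\]
and let \(f_i(g)=f_{i-1}(g)\) otherwise. By induction, \(f_i\) is at bounded distance from \(f\), and it is smooth with bounded differential on the union of the open unit balls around \(\Gamma_1\cup\ldots\cup\Gamma_i\). For \(i=n\) these balls cover \(G\).
\end{proof}

For \(g\in G\) and \(r\geq 1\) consider the rescaled map
\[f^{g,r}(h)=\delta_{1/r}\bigl(f(g)^{-1}f(g\,\delta_rh)\bigr).\]
If \(f\) is regular, then \(F=f^{g,r}\) satisfies, uniformly in \(g\) and \(r\),
\begin{equation}\label{eq:almost_contact}
(F^{-1}X_lF)_1=O(1)\quad\text{and}\quad (F^{-1}X_lF)_k=O(1/r)\quad\text{for }k\geq 2.
\end{equation}

\begin{lemma}\label{res:blowdown}
Let \(f\) be a quasi-isometry of a rigid Carnot group. There is a compact set \(K\subset\Aut_\delta(G)\) such that, for all \(g_n\in G\) and \(r_n\to\infty\), a subsequence of \((f^{g_n,r_n})\) converges locally uniformly to an element of \(K\).
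\end{lemma}
\begin{proof}
These maps fix \(0\) and have the same multiplicative constant \(\Lambda\) as \(f\). Their additive constants and their constants of coarse density tend to zero. By the Arzel\`a--Ascoli argument, a subsequence converges to a \(\Lambda\)-bi-Lipschitz homeomorphism, which is a graded automorphism. The \(\Lambda\)-bi-Lipschitz graded automorphisms form a compact set.
\end{proof}

\subsection{Curves and approximate automorphisms}
The next two lemmas will be used to pass from information on \(\pi\circ f\) to information on \(f\).

\begin{lemma}\label{res:curves}
For \(b>0\) there is \(C>0\) with the following property. Let \(c,c'\colon[0,1]\to G\) be Lipschitz curves starting at \(0\) whose left logarithmic derivatives \(\xi,\xi'\) are bounded by \(b\). Then
\[\abs{c(1)^{-1}c'(1)}\leq C\sup_{0\leq t\leq1}\abs*{\int_0^t(\xi'-\xi)}.\]
\end{lemma}
\begin{proof}
Realize \(G\) as a group of unipotent matrices. The derivative of \(c'c^{-1}\) is \(c'(\xi'-\xi)c^{-1}\). The matrices \(c'\), \(c^{-1}\) and their derivatives are bounded in terms of \(b\). So an integration by parts gives the claimed bound for \(c'(1)c(1)^{-1}-1\). Now conjugate by \(c(1)\) and apply the logarithm, which is a polynomial.
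\end{proof}

Let \(\lie{f}\) be the free nilpotent Lie algebra of step \(s\) over \(V_1\), and let \(\lie{r}\) be the kernel of the canonical map \(p\colon\lie{f}\to\lie{g}\). The group \(\GL(V_1)\) acts on \(\lie{f}\), and \(\Aut_\delta(G)\) is the stabilizer of \(\lie{r}\). Fix a basis \(\Sigma\) of \(\lie{r}\).

\begin{lemma}\label{res:near_automorphism}
For each compact set \(K'\subset\GL(V_1)\) there are \(C>0\) and a compact set \(K''\subset\Aut_\delta(G)\) such that for every \(M\in K'\) there is \(A\in K''\) with
\[\norm{A-M}\leq C\sum_{\sigma\in\Sigma}\abs{p(M\sigma)}.\]
\end{lemma}
\begin{proof}
On \(K'\) the sum is comparable to \(\dist(M\lie{r},\lie{r})\), measured in the Grassmannian. The orbit map \(M\mapsto M\lie{r}\) has constant rank. Hence the rank theorem gives the estimate near each point of \(\Aut_\delta(G)\). Finitely many of these neighbourhoods cover \(K'\cap\Aut_\delta(G)\). On the rest of \(K'\) the sum has a positive lower bound, and one can take \(A=1\).
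\end{proof}

\section{The contact operator}\label{sec:contact}
In Sections~\ref{sec:contact} to~\ref{sec:step_two} the group \(G\) is rigid. We write \(a\lesssim b\) if \(a\leq Cb\), where \(C\) may depend on \(G\) and on the map under consideration, but not on points, curves or scales.

\subsection{A representation formula}
We show that averages of \(v_1\) with enough cancellation can be recovered from \(Lv\). For systems with constant coefficients, formulas of this kind go back to Smith \cite{smith}.

\begin{proposition}\label{res:representation}
There is \(n_0\geq 1\) with the following property. Suppose that \(\psi\in\Test(G)\) annihilates all polynomials of degree at most \(n_0\). Then there are \(\tau_{k,l}\in\Test(G,\Hom(V_k,V_1))\) with vanishing integral such that
\begin{equation}\label{eq:representation}
\int_G\psi\, v_1=\sum_{k,l}\int_G\tau_{k,l}\,(Lv)_{k,l}
\end{equation}
for all \(\lie{g}\)-valued distributions \(v\).
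\end{proposition}
\begin{proof}
Denote by \(\Env_n\) the left-invariant differential operators and by \(P_n\) the polynomials that are homogeneous of degree \(n\). The pairing \((D,q)\mapsto Dq(0)\) between them is perfect, see \cite[Proposition~1.30]{follandstein}. It induces a perfect pairing between
\[\mathcal{M}_n=\bigoplus_{k=1}^s\Env_{n+k-1}\otimes V_k^*\quad\text{and}\quad\mathcal{P}_n=\bigoplus_{k=1}^sP_{n+k-1}\otimes V_k.\]
Let \(\mathcal{N}_n\subset\mathcal{M}_n\) be spanned by the operators \(v\mapsto D\lambda((Lv)_{k,l})\) with \(D\in\Env_{n+k-2}\) and \(\lambda\in V_k^*\). For \(v\in\mathcal{P}_n\) the polynomial \((Lv)_{k,l}\) is homogeneous of degree \(n+k-2\). Therefore, the annihilator of \(\mathcal{N}_n\) is \(\mathcal{P}_n\cap\ker L\). By Definition~\ref{def:rigid}\ref{item:finite} this space is zero for some \(n\geq 1\), which we fix. Then \(\mathcal{N}_n=\mathcal{M}_n\). In particular, for each \(D\in\Env_n\) there are \(D_{k,l}\in\Env_{n+k-2}\otimes\Hom(V_k,V_1)\) with
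\begin{equation}\label{eq:elimination}
Dv_1=\sum_{k,l}D_{k,l}(Lv)_{k,l}.
\end{equation}

Let \(n_0=sn\). Then \(\psi\) annihilates the polynomials of ordinary degree less than \(n\). It is a standard consequence that \(\psi=\sum_{\abs{\alpha}=n}\partial^\alpha\psi_\alpha\) with \(\psi_\alpha\in\Test(G)\), where we use linear coordinates adapted to the grading. Each \(\partial^\alpha\) is homogeneous of degree at least \(n\). So it is a combination, with polynomial coefficients, of left-invariant operators of degree at least \(n\). As \(V_1\) generates \(\lie{g}\), it is a sum of terms \(qD'D\) with a polynomial \(q\), a left-invariant operator \(D'\) and \(D\in\Env_n\). Insert \eqref{eq:elimination} and integrate by parts to obtain \eqref{eq:representation}. Each \(\tau_{k,l}\) is a sum of terms in which the transpose of some \(D_{k,l}\) is applied to a test function. These have vanishing integral since \(n+k-2\geq1\).
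\end{proof}

\subsection{Dyadic decomposition}
For \(\psi\in\Test(G)\) and \(j\geq 0\) define
\[T_j^\psi w(g)=\int_G\psi(h)\,w(g\,\delta_{2^j}h)\diff h.\]
One computes \(X T^\psi_jw=-2^{-j}T_j^{X^R\psi}w\) for \(X\in V_1\). Choose \(\kappa\in\Test(G)\) such that \(\int\kappa q=q(0)\) for all polynomials \(q\) of degree at most \(n_0\). Set
\[S_{-1}w=w,\qquad S_jw=T_j^\kappa w\ \text{ for }j\geq0,\qquad \Delta_j=S_j-S_{j+1}.\]
Note that \(S_j\pi=\pi\). For \(j\geq0\) one has \(\Delta_j=T_j^{\psi_0}\), where \(\psi_0\) does not depend on \(j\) and annihilates the polynomials of degree at most \(n_0\). Let \(\Psi\) be the finite set consisting of \(\psi_0\) and all \(X_l^R\psi_0\) and \(X_l^RX_{l'}^R\psi_0\). Proposition~\ref{res:representation} applies to every element of \(\Psi\).

\begin{definition}
The \emph{amplitudes} of a Lipschitz map \(w\colon G\to V_1\) are \(a_{-1}=1\) and
\[a_j=\max_{\psi\in\Psi}\,\norm{T_j^\psi w}_\infty\quad\text{for }j\geq0.\]
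\end{definition}

The Lipschitz condition gives \(a_j\lesssim 2^j\) and \(\norm{\nabla^2S_jw}_\infty\lesssim2^{-j}\) for \(j\geq0\). Hence \(\nabla^2S_jw\) is the sum of all \(\nabla^2\Delta_iw\) with \(i\geq j\), and we obtain
\begin{align}
\norm{\Delta_jw}_\infty+2^j\norm{\nabla\Delta_jw}_\infty&\lesssim a_j&&\text{for }j\geq-1,\label{eq:pieces}\\
\norm{\nabla^2S_jw}_\infty&\lesssim\sum_{i\geq j}4^{-i}a_i&&\text{for }j\geq0.\label{eq:second_derivative}
\end{align}

\begin{lemma}\label{res:bounded_amplitudes}
Suppose that the amplitudes of a Lipschitz map \(w\colon G\to V_1\) are bounded. Then \(\nabla S_jw\) converges uniformly to a constant linear map \(A\colon V_1\to V_1\). The map \(u=w-A\pi\) satisfies
\begin{equation}\label{eq:zygmund}
\norm{\Delta_ju}_\infty+2^j\norm{\nabla\Delta_ju}_\infty+2^j\norm{\nabla S_ju}_\infty\lesssim1\quad\text{for }j\geq-1
\end{equation}
and \(\abs{u(g)-u(h)}\lesssim\log(2+d(g,h))\) for all \(g,h\in G\).
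\end{lemma}
\begin{proof}
By \eqref{eq:pieces}, consecutive terms of the sequence \((\nabla S_jw)\) differ by \(O(2^{-j})\). The limit is constant because \(\norm{\nabla^2S_jw}_\infty\to0\). This proves \eqref{eq:zygmund}. It follows that \(\norm{u-S_ju}_\infty\lesssim j+1\), and therefore
\[\abs{u(g)-u(h)}\lesssim j+1+2^{-j}d(g,h)\quad\text{for all }j\geq0.\]
Choose \(j\) such that \(2^j\) is comparable to \(2+d(g,h)\).
\end{proof}

\section{The logarithmic estimate}\label{sec:log}
Fix a regular quasi-isometry \(f\) of \(G\), and let \(a_j\) be the amplitudes of \(w=\pi\circ f\). Our aim is to show that they are bounded. For \(j\geq-1\) put
\[E_j=\sum_{i\geq-1}\min\{1,4^{j-i}\}\,a_i\quad\text{and}\quad\varepsilon_j=2^{-j}E_j.\]
Then \(E_j\geq\max\{1,a_j\}\), so that \(\varepsilon_j\geq2^{-j}\).

\subsection{Approximation by automorphisms}
For every \(\sigma\in\Sigma\) choose a horizontal curve in \(\exp\lie{f}\), defined on \([0,1]\), that joins \(0\) to \(\sigma\). Denote its left logarithmic derivative by \(\xi_\sigma\). Its projection \(c_\sigma\) to \(G\) is closed. Fix a closed ball \(B\) around \(0\) in \((G,d)\) whose interior contains all \(c_\sigma\), the supports of all \(\psi\in\Psi\) and those of the corresponding \(\tau_{k,l}\).

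\begin{lemma}\label{res:approximation}
The sequence \((\varepsilon_j)\) tends to zero. Moreover, there are \(j_0\geq0\) and a compact set \(K''\subset\Aut_\delta(G)\) with the following property. For all \(j\geq j_0\) and \(g\in G\) there is \(A\in K''\) such that, for all \(h\in B\),
\[\abs*{h^{-1}\cdot A^{-1}f^{g,2^j}(h)}\lesssim\varepsilon_j\quad\text{and}\quad\norm{\nabla S_jw(g\,\delta_{2^j}h)-A}\lesssim\varepsilon_j.\]
\end{lemma}
\begin{proof}
Write \(F=f^{g,2^j}\) and \(M=\nabla S_jw(g)\), which is a linear map \(V_1\to V_1\). For \(\psi\in\Psi\) one has
\[2^{-j}T_j^\psi w(g)=\int_G\psi\cdot(\pi\circ F)\quad\text{and}\quad MX_l=-\int_GX_l^R\kappa\cdot(\pi\circ F).\]
If \(F\) is replaced by a graded automorphism \(A\), the first integral is zero and the second expression equals \(AX_l\). So Lemma~\ref{res:blowdown} shows that \(a_j=o(2^j)\), which implies \(\varepsilon_j\to0\). It also shows that there is \(j_0\) such that \(M\) stays in a compact set \(K'\subset\GL(V_1)\) for \(j\geq j_0\) and all \(g\).

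Integrating \eqref{eq:second_derivative} along geodesics gives \(\norm{\nabla S_jw(g\,\delta_{2^j}h)-M}\lesssim\varepsilon_j\) for \(h\in B\). Integrate once more and use that \(\norm{w-S_jw}_\infty\lesssim E_j\) by \eqref{eq:pieces}. This yields
\begin{equation}\label{eq:flat}
\abs{\pi(F(h))-M\pi(h)}\lesssim\varepsilon_j\quad\text{for }h\in B.
\end{equation}
Compare the closed curve \(F\circ c_\sigma\) to the curve in \(G\) that starts at \(0\) and has logarithmic derivative \(M\xi_\sigma\). The latter ends at \(p(M\sigma)\). The primitives of the two logarithmic derivatives differ by \(O(\varepsilon_j)\). This follows from \eqref{eq:flat} in the first layer and from \eqref{eq:almost_contact} in the others. Hence \(\abs{p(M\sigma)}\lesssim\varepsilon_j\) by Lemma~\ref{res:curves}, and Lemma~\ref{res:near_automorphism} gives \(A\in K''\) with \(\norm{A-M}\lesssim\varepsilon_j\).

This proves the second inequality. Moreover, \eqref{eq:flat} holds with \(A\) in place of \(M\). For the first inequality, apply Lemma~\ref{res:curves} in the same way to a geodesic from \(0\) to \(h\) and its image under \(A^{-1}F\).
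\end{proof}

\subsection{The recursion}
The next step is to linearize the contact equation. One of the quadratic terms cannot be estimated pointwise. We order its two factors by their scale, as in Bony's paraproduct \cite{bony}.

\begin{proposition}\label{res:recursion}
There is \(C_1\geq1\) such that
\[a_j\leq C_1\sum_{i=-1}^j\varepsilon_iE_i\quad\text{for all }j\geq-1.\]
\end{proposition}
\begin{proof}
The sum is at least \(1\), so it suffices to consider \(j\geq j_0\). Fix \(g\in G\) and let \(A\) be as in Lemma~\ref{res:approximation}. Put \(F=A^{-1}f^{g,2^j}\) and define \(v\colon G\to\lie{g}\) by \(F(h)=h\cdot v(h)\). All estimates below are on \(B\), where \(v=O(\varepsilon_j)\). As \(A\) lies in a compact set, \(F\) satisfies \eqref{eq:almost_contact} with \(r=2^j\).

For \(X=X_l\) the formula for the derivative of the exponential map reads
\[F^{-1}XF=e^{-\ad v}X+\frac{1-e^{-\ad v}}{\ad v}\,Xv.\]
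It shows first that \(Xv=O(1)\), and then that
\[F^{-1}XF=X+Xv+[X,v]-\tfrac12[v,Xv]+O(\varepsilon_j^2).\]
Look at the components in \(V_k\) for \(k\geq2\), where the left hand side is \(O(2^{-j})\). We find that \(Xv_k=O(\varepsilon_j)\) for these \(k\). Inserting this into \([v,Xv]\) gives
\[(Lv)_{k,l}=\tfrac12[v_{k-1},X_lv_1]+O(\varepsilon_j^2+2^{-j}).\]
Let \(\psi\in\Psi\). It annihilates the constants and \(\pi\), so that \(\int\psi v_1=2^{-j}A^{-1}T_j^\psi w(g)\). By Proposition~\ref{res:representation},
\begin{equation}\label{eq:quadratic}
2^{-j}\abs{T_j^\psi w(g)}\lesssim\varepsilon_j^2+2^{-j}+\sum_{k,l}\abs*{\int_G\tau_{k,l}\,[v_{k-1},X_lv_1]}.
\end{equation}
For \(k\geq3\), the functions \(v_1\), \(v_{k-1}\) and \(X_lv_{k-1}\) are all \(O(\varepsilon_j)\). An integration by parts shows that the corresponding integrals are \(O(\varepsilon_j^2)\).

For \(k=2\), write \(v_1=y_{-1}+y_0+\ldots+y_j\) with
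\begin{align*}
y_i(h)&=2^{-j}A^{-1}\Delta_iw(g\,\delta_{2^j}h)\qquad\text{for }i<j,\\
y_j(h)&=2^{-j}A^{-1}\bigl(S_jw(g\,\delta_{2^j}h)-w(g)\bigr)-\pi(h).
\end{align*}
Let \(Y_i=y_{-1}+\ldots+y_i\) and \(Y_{-2}=0\). We claim that
\[\abs{Y_i}\lesssim2^{-j}E_i\quad\text{and}\quad\abs{y_i}+\abs{\nabla y_i}\lesssim\varepsilon_i\quad\text{for }-1\leq i\leq j.\]
For \(i<j\) this follows from \eqref{eq:pieces}. For \(i=j\) it follows from \(Y_j=v_1\), \(y_j=v_1-Y_{j-1}\) and Lemma~\ref{res:approximation}. Now use the identity
\[[v_1,Xv_1]=\sum_{i=-1}^j\Bigl([Y_i,Xy_i]-[Xy_i,Y_{i-1}]+X[y_i,Y_{i-1}]\Bigr),\]
and move the derivative in the last term onto \(\tau_{2,l}\). The integrals with \(k=2\) are then bounded by a multiple of \(2^{-j}\sum_{i\leq j}\varepsilon_iE_i\). Since \(\varepsilon_j^2=2^{-j}\varepsilon_jE_j\), the claim follows from \eqref{eq:quadratic} by taking the supremum over \(g\) and \(\psi\).
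\end{proof}

\begin{proposition}\label{res:amplitudes_of_qi}
The amplitudes of \(\pi\circ f\) are bounded.
\end{proposition}
\begin{proof}
For \(\theta>0\) consider the weights \(\omega_j=2^{j/4}+\theta\,2^j\), \(j\geq-1\). They satisfy \(\omega_j\geq1/2\) and
\[\sum_{i=-1}^j\omega_i\leq7\omega_j,\qquad\sum_{i\geq-1}\min\{1,4^{j-i}\}\,\omega_i\leq8\omega_j.\]
The number \(\mu=\sup_jE_j/\omega_j\) is finite as \((\varepsilon_j)\) is bounded. Choose \(i_0\) such that \(\varepsilon_i\leq(112\,C_1)^{-1}\) for \(i>i_0\), and put \(C_2=C_1\sum_{i\leq i_0}\varepsilon_iE_i\). Proposition~\ref{res:recursion} gives
\[a_j\leq C_2+\frac{\mu}{16}\,\omega_j\leq\Bigl(2C_2+\frac{\mu}{16}\Bigr)\omega_j.\]
Therefore, \(E_j\leq(16C_2+\mu/2)\,\omega_j\) for all \(j\), which means that \(\mu\leq32C_2\). This bound does not depend on \(\theta\), so that \(E_j\leq32C_2\,2^{j/4}\). Hence the series \(\sum_i\varepsilon_iE_i=\sum_i2^{-i}E_i^2\) converges. Now apply Proposition~\ref{res:recursion} again.
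\end{proof}

\begin{theorem}\label{res:log}
Let \(f\) be a quasi-isometry of a rigid Carnot group \(G\). There are a unique \(A_f\in\Aut_\delta(G)\) and a constant \(C\geq0\) such that
\[\abs*{\pi(f(g))-\pi(f(h))-A_f(\pi(g)-\pi(h))}\leq C\log(2+d(g,h))\quad\text{for all }g,h\in G.\]
\end{theorem}
\begin{proof}
By Lemma~\ref{res:regular} we can assume that \(f\) is regular. Proposition~\ref{res:amplitudes_of_qi} and Lemma~\ref{res:bounded_amplitudes} give the estimate with the linear map \(A_f=\lim_j\nabla S_j(\pi\circ f)(0)\). It belongs to the compact set \(K''\) from Lemma~\ref{res:approximation}. The estimate determines \(A_f\) because the logarithm is sublinear.
\end{proof}

In particular, \(A_f\) is the only limit that occurs in Lemma~\ref{res:blowdown}. The assignment \(f\mapsto A_f\) induces a split surjective homomorphism from the quasi-isometry group of \(G\) onto \(\Aut_\delta(G)\).

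\section{Groups of step two}\label{sec:step_two}
Suppose now that the rigid group \(G\) has step two. Its multiplication is
\[(x,z)(x',z')=\bigl(x+x',z+z'+\tfrac12[x,x']\bigr).\]
The vertical part of the left logarithmic derivative of a curve \((x,z)\) is \(\dot z-\frac12[x,\dot x]\). For Lipschitz maps \(w,w'\colon G\to V_1\) and a horizontal curve \(c\), we write \(\int_c[w,\dd w']\) for the integral of \([w\circ c,\frac{\dd}{\dd t}(w'\circ c)]\).

\begin{definition}
The expression \(\alpha=[w,\dd w']\) is \emph{coarsely exact} if \(\abs{\oint_c\alpha}\lesssim\ell(c)\) for all closed horizontal curves \(c\). A \emph{coarse primitive} of \(\alpha\) is a map \(\zeta\colon G\to V_2\) such that
\[\abs*{\zeta(h)-\zeta(g)-\int_c\alpha}\lesssim\ell(c)\]
for all \(g,h\in G\) and all horizontal curves \(c\) from \(g\) to \(h\).
\end{definition}

\begin{lemma}\label{res:primitive}
A coarse primitive of \(\alpha\) exists if and only if \(\alpha\) is coarsely exact. Coarse primitives are locally Lipschitz. If \(\zeta\) is one of them, the others are the maps \(\zeta+\varphi\) with \(\varphi\colon G\to V_2\) Lipschitz.
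\end{lemma}
\begin{proof}
Only the existence needs an argument. We treat each coordinate of \(V_2\) separately. Suppose that \(\abs{\oint_c\alpha}\leq C\ell(c)\) for all closed horizontal curves. Let \(\zeta(g)\) be the infimum of \(\int_c\alpha+C\ell(c)\) over the horizontal curves from \(0\) to \(g\). Closing them up with a fixed curve shows that it is finite. For \(c\) from \(g\) to \(h\), concatenation gives \(\zeta(h)\leq\zeta(g)+\int_c\alpha+C\ell(c)\). The reversed curve gives the opposite bound.
\end{proof}

\subsection{The space of displacements}
\begin{definition}
Let \(\Disp\) be the vector space of all Lipschitz maps \(u\colon G\to V_1\) such that \([u,\dd\pi]\) is coarsely exact and \(u(g)=o(d(0,g))\) as \(g\to\infty\).
\end{definition}

\begin{proposition}\label{res:displacements}
Every \(u\in\Disp\) satisfies \eqref{eq:zygmund} and \(\abs{u(g)-u(h)}\lesssim\log(2+d(g,h))\). Furthermore, \(u\) has bounded mean oscillation: for all balls \(D\subset G\),
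\[\inf_{b\in V_1}\frac1{\abs{D}}\int_D\abs{u-b}^2\lesssim1.\]
\end{proposition}
\begin{proof}
Let \(\varphi\) be a coarse primitive of \([u,\dd\pi]\) and put \(v=(u,\varphi)\). The distributions \(e_l=(Lv)_{2,l}=X_l\varphi-[u,X_l]\) are bounded functions. Apply \eqref{eq:representation} to \(h\mapsto\delta_{2^{-j}}v(g\,\delta_{2^j}h)\). For \(\psi\in\Psi\) this gives
\begin{equation}\label{eq:singular_integral}
T_j^\psi u=\sum_lT_j^{\tau_{2,l}}e_l.
\end{equation}
So the amplitudes of \(u\) are bounded. The linear map in Lemma~\ref{res:bounded_amplitudes} is zero since \(u\) grows sublinearly. This proves the first claim.

For balls of radius at most \(1\), the second claim follows from the Lipschitz condition. Let \(D\) have radius between \(2^{J-1}\) and \(2^J\) with \(J\geq1\), and write
\[u=\Delta_{-1}u+\sum_{j=0}^{J-1}\Delta_ju+S_Ju.\]
By \eqref{eq:zygmund}, the first and the last term have bounded oscillation on \(D\). By \eqref{eq:singular_integral}, the sum in the middle equals \(\sum_l\sum_{j<J}T_j^{\tau_{2,l}}(1_{D'}e_l)\) on \(D\), where \(D'\) is a concentric ball with \(\abs{D'}\lesssim\abs{D}\). For a test function \(\tau\) with vanishing integral, the operators \(\sum_{j=0}^{J-1}T_j^\tau\) are bounded on \(L^2(G)\) uniformly in \(J\). This is the almost orthogonality argument of Knapp and Stein \cite{knappstein}, see also \cite[Chapter~XIII, \S5.3]{stein}. Hence the square of the middle term has integral \(O(\abs{D})\) over \(D\).
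\end{proof}

The following lemma allows us to drop the nonlinear term in the equation for a quasi-isometry.

\begin{lemma}\label{res:area}
If a Lipschitz map \(u\colon G\to V_1\) satisfies \eqref{eq:zygmund}, then \([u,\dd u]\) is coarsely exact. In this case, \([\pi+u,\dd(\pi+u)]\) is coarsely exact if and only if \([u,\dd\pi]\) is.
\end{lemma}
\begin{proof}
Let \(c\) be a closed horizontal curve. As \(\norm{\nabla S_ju}_\infty\to0\), an integration by parts gives
\[\oint_c[u,\dd u]=\sum_{i\geq-1}\oint_c[u,\dd\Delta_iu]=\sum_{i\geq-1}\Bigl(\oint_c[u-S_{i+1}u,\dd\Delta_iu]+\oint_c[\Delta_iu,\dd S_{i+1}u]\Bigr).\]
By \eqref{eq:zygmund}, the summand with index \(i\) is \(O((i+3)2^{-i}\ell(c))\). This proves the first claim. Since \(c\) is closed and horizontal, \(\oint_c[\pi,\dd\pi]=0\). Therefore,
\[\oint_c[\pi+u,\dd(\pi+u)]=2\oint_c[u,\dd\pi]+\oint_c[u,\dd u].\qedhere\]
\end{proof}

\subsection{Classification}
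\begin{definition}
Let \(u\in\Disp\) and \(w=\pi+u\). A \emph{lift} of \(u\) is a map \((w,\zeta)\colon G\to G\), where \(\zeta\) is a coarse primitive of \(\frac12[w,\dd w]\).
\end{definition}

\begin{theorem}\label{res:classification}
Let \(G\) be a rigid Carnot group of step two.
\begin{enumerate}
\item\label{item:lifts} Every \(u\in\Disp\) has a lift \((\pi+u,\zeta)\). Its lifts are exactly the maps \((\pi+u,\zeta+\varphi)\) with \(\varphi\colon G\to V_2\) Lipschitz.
\item\label{item:are_qi} Every lift is a quasi-isometry.
\item\label{item:all_qi} Every quasi-isometry of \(G\) is at bounded distance from \(A\circ F\), where \(A\in\Aut_\delta(G)\) and \(F\) is a lift of some \(u\in\Disp\). It determines \(A\), and it determines \(u\) up to a bounded map.
\end{enumerate}
\end{theorem}
\begin{proof}
Claim \ref{item:lifts} follows from Proposition~\ref{res:displacements} and Lemmas~\ref{res:area} and~\ref{res:primitive}.

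For \ref{item:are_qi}, let \(F=(w,\zeta)\) be a lift of \(u\). Let \(c\) be a geodesic of length \(t\) from \(g\) to \(h\). Then
\begin{align*}
g^{-1}h&=\Bigl(\pi(h)-\pi(g),\ \tfrac12\int_c[\pi-\pi(g),\dd\pi]\Bigr),\\
F(g)^{-1}F(h)&=\Bigl(w(h)-w(g),\ \tfrac12\int_c[w-w(g),\dd w]+O(t)\Bigr).
\end{align*}
Along \(c\) the map \(\tilde u=u-u(g)\) is \(O(\log(2+t))\). The two integrals differ by
\[\int_c[\tilde u,\dd w]+\int_c[\tilde u,\dd\pi]+[\pi(h)-\pi(g),\tilde u(h)]=O(t\log(2+t)).\]
It follows that
\begin{equation}\label{eq:almost_isometry}
d\bigl(g^{-1}h,F(g)^{-1}F(h)\bigr)\lesssim1+\sqrt{t\log(2+t)}.
\end{equation}
So \(F\) is a quasi-isometric embedding. Write \(F(0)^{-1}F(h)=h\cdot v(h)\). The map \(v\) is continuous, and \(d(0,v(h))=o(d(0,h))\) by \eqref{eq:almost_isometry}. Hence \(h\mapsto h\cdot\delta_rv(h)\) for \(r\in[0,1]\) is a proper homotopy from the identity to \(F(0)^{-1}F\). Thus \(F\) has degree one and is surjective.

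For \ref{item:all_qi}, we can assume that the quasi-isometry \(f\) is regular. Then \(F=A_f^{-1}\circ f\) is regular as well and \(A_F=1\). Write \(F=(w,\zeta)\) and \(u=w-\pi\). By Proposition~\ref{res:amplitudes_of_qi} and Lemma~\ref{res:bounded_amplitudes}, \(u\) satisfies \eqref{eq:zygmund} and grows sublinearly. Regularity says that \(X_l\zeta-\frac12[w,X_lw]\) is bounded, so that \(\zeta\) is a coarse primitive of \(\frac12[w,\dd w]\). By Lemma~\ref{res:area}, \(u\) belongs to \(\Disp\), and \(F\) is a lift of it. Uniqueness follows by applying \(\pi\), as the elements of \(\Disp\) grow sublinearly.
\end{proof}

\section{The questions of Xie}\label{sec:questions}
The two constructions in this section do not require rigidity.

\subsection{Logarithmic translations}
The logarithmic spiral map of the plane applies to each point a rotation whose angle grows logarithmically with the distance from the origin. We use a left translation instead of the rotation.

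\begin{proposition}\label{res:spiral}
Let \(N\) be a simply connected nilpotent Lie group with a left-invariant Riemannian distance \(d_N\). Let \(W\in\lie{n}\) be such that \([W,\lie{n}]\) is central. Choose a smooth function \(\rho\) with \(\abs{\rho-d_N(e,\,\cdot\,)}\leq1\) and \(\abs{\dd\rho}\leq2\). For sufficiently small \(\varepsilon>0\),
\[\Phi(g)=\exp\bigl(\varepsilon\log(3+\rho(g))\,W\bigr)\cdot g\]
is a bi-Lipschitz diffeomorphism of \((N,d_N)\).
\end{proposition}
\begin{proof}
By the Jacobi identity, \(W\) commutes with \([\lie{n},\lie{n}]\). So \(g\mapsto[\log g,W]\) is a homomorphism into a vector space and, therefore, Lipschitz. It follows that
\[\abs{\Ad(g^{-1})W}=\abs{W-[\log g,W]}\leq C(3+\rho(g)).\]
For \(Y\in\lie{n}\) one computes
\[\Phi^{-1}Y\Phi=Y+\varepsilon\,\frac{Y\rho}{3+\rho}\,\Ad(g^{-1})W.\]
If \(\varepsilon\leq(4C)^{-1}\), the second term has norm at most \(\abs{Y}/2\). Then the differential of \(\Phi\) and its inverse have norm at most \(2\). As \(N\) is complete, \(\Phi\) is a covering map. It is a diffeomorphism because \(N\) is simply connected.
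\end{proof}

\begin{theorem}\label{res:q1q2}
\leavevmode
\begin{enumerate}
\item\label{item:q2} Let \(N\) be a non-Abelian simply connected nilpotent Lie group, and let \(N_r\) be the last non-trivial term of its lower central series. There is a quasi-isometry \(\Phi\) of \(N\) such that \(\Phi(N_r)\) lies in no bounded neighbourhood of a coset of \(N_r\).
\item\label{item:q1} Every Carnot group of step two has a quasi-isometry \(\Phi\) for which \(\abs{\pi(\Phi(z))}\) grows logarithmically along \(z\in V_2\). In particular, the estimate in Theorem~\ref{res:log} is sharp for every rigid group of step two, and \(\Phi\) is not at bounded distance from a generalized affine map.
\end{enumerate}
Hence the answers to \textup{(Q1)} and \textup{(Q2)} are negative.
\end{theorem}
\begin{proof}
The quotient of \(\lie{n}\) by its centre is non-zero and nilpotent, so it has a non-zero centre. Hence there is a non-central \(W\) as in Proposition~\ref{res:spiral}. As \(N_r\) is central, \(W\) has non-zero image in the Lie algebra of \(N/N_r\). The function \(\rho\) is unbounded on \(N_r\). Therefore, the image of \(\Phi(N_r)\) in \(N/N_r\) is unbounded, which proves \ref{item:q2}.

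For \ref{item:q1}, take any non-zero \(W\in V_1\). Then \(\pi(\Phi(z))=\varepsilon\log(3+\rho(z))W\) for \(z\in V_2\). On the other hand, \(\pi\circ f\) is constant on \(V_2\) for every generalized affine map \(f\).
\end{proof}

\begin{remark}
Proposition~\ref{res:spiral} shows that Theorem~\ref{res:log} is sharp whenever \(V_1\) contains a non-zero \(W\) with \([W,\lie{g}]\) central. For the other rigid groups we do not know when the logarithm can be replaced by a constant.
\end{remark}

\subsection{A jet group over the Heisenberg group}
To answer (Q3) we use one of the jet spaces over Carnot groups, which are studied in \cite{golowarhurst}. Our map adds the jet of a fixed function. For jets over the real line, such maps appear in \cite{xiefiliform}.

Let \(H\) be the three-dimensional Heisenberg group, whose Lie algebra has a basis \(X,Y,T\) with \([X,Y]=T\). Denote by \(P_k\) the polynomials on \(H\) that are homogeneous of degree \(k\), and put \(P=P_0\oplus P_1\oplus P_2\). This space has dimension \(7\). For a function \(q\) on \(H\) let \((\lambda_hq)(k)=q(hk)\). Then \(N=H\times P\) is a group with multiplication
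\[(h,q)(h',q')=(hh',\lambda_{h'}q+q').\]
The bracket of \(\xi\in\lie{h}\) and \(q\in P\) is \(-\xi^Rq\). Therefore, \(N\) is a Carnot group of step three with layers
\[V_1=\R X\oplus\R Y\oplus P_2,\qquad V_2=\R T\oplus P_1,\qquad V_3=P_0.\]
The action of \(\lie{h}\) on \(P\) is faithful, and only the constants are invariant. So the centre of \(N\) is the line \(P_0\). In particular, \(N\) is not a direct product of two non-trivial Carnot groups, and it has no Heisenberg factor.

\begin{theorem}\label{res:q3}
There is a diffeomorphism of \(N\) that is bi-Lipschitz for the Carnot distance and does not map \([N,N]\) into a coset of \([N,N]\). Hence the answer to \textup{(Q3)} is negative.
\end{theorem}
\begin{proof}
Let \(\varphi\in\Test(H)\). Denote by \(J_k(h)\in P_k\) the homogeneous part of degree \(k\) of the Taylor series of \(\lambda_h\varphi\) at \(0\). Put \(J=J_0+J_1+J_2\) and
\[F(h,q)=(h,q+J(h)).\]
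This is a diffeomorphism, and its inverse is obtained by replacing \(\varphi\) with \(-\varphi\).

The left logarithmic derivative of a curve \((h,q)\) in \(N\) is \((\xi,\dot q-\xi^Rq)\), where \(\xi\) is that of \(h\). Applying \(F\) adds \((0,(\xi J)(h)-\xi^R(J(h)))\) to it. Suppose that the curve is horizontal, so that \(\xi\in\R X\oplus\R Y\). Then \(\xi^R\) lowers the degree by one. The derivative of \(h\mapsto\lambda_h\varphi\) along \(\xi\) is \(\xi^R\lambda_h\varphi\). Comparing Taylor series gives \((\xi J_k)(h)=\xi^R(J_{k+1}(h))\), and therefore
\[(\xi J)(h)-\xi^R(J(h))=\xi^R(J_3(h))\in P_2\subset V_1.\]
As \(J_3\) has compact support, this term is bounded by a multiple of \(\abs{\xi}\). So \(F\) maps horizontal curves to horizontal curves and increases their length by at most a constant factor. The same holds for \(F^{-1}\), and \(F\) is bi-Lipschitz.

Now choose \(\varphi\) with \(J_2(0)\neq0\). The points \((tT,0)\) for \(t\in\R\) belong to \([N,N]\). The class of \(F(tT,0)\) in \(N/[N,N]\cong V_1\) is \(J_2(tT)\). It is non-zero for \(t=0\) and vanishes for large \(t\).
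\end{proof}

\end{document}
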